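# Recurrence and equidistribution of random walks whose Zariski closure is generated by unipotents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega=G/\Lambda$ be a finite-volume homogeneous space and $\mu$ a probability measure on $G$. Suppose that the Zariski closure $H$ of the group spanned by the support of $\mu$ is generated by unipotents. Under a moment condition, satisfied by all compactly supported measures, we prove that from every starting point almost every trajectory of the $\mu$-walk has no escape of mass. If $H$ is perfect, a finite first moment suffices and the $n$-step distributions are tight. This settles the recurrence problem of Eskin and Margulis in the corrected forms proposed by Bénard and de Saxcé. On arithmetic quotients, we prove moreover that almost every trajectory equidistributes toward a homogeneous measure determined by its origin. For these spaces, this unifies the equidistribution theorems of Ratner and of Benoist–Quint.

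## 1. Introduction

Let $G$ be a real Lie group, $\Lambda$ a lattice in $G$, and $\mu$ a Borel probability measure on $G$. Independent instructions $g_1,g_2,\dots$ of law $\mu$ move a point $x\in\Omega=G/\Lambda$ along the trajectory $x_n=g_n\cdots g_1x$. One would like to know, for every origin $x$, whether the trajectory spends most of its time in a compact set, and whether it equidistributes.

Both questions have a positive answer in two opposite situations. When $\mu$ is the Dirac mass at a unipotent element, this is the work of Margulis, Dani [Da] and Ratner [R1, R2]. When the Zariski closure $H$ of the group generated by the support is connected semisimple without compact factors, it is the work of Eskin–Margulis [EM] and Benoist–Quint [BQ1, BQ2, BQ3]. Eskin–Lindenstrauss [EL] and Bénard–de Saxcé [BS] extended the latter to measures with a finite first moment.

In both situations $H$ is generated by unipotents, and Eskin and Margulis suggested that this alone should force recurrence. Breuillard [Br] observed that for a unipotent walk the laws of $x_n$ need not be tight. Bénard and de Saxcé [BS, §7] therefore proposed two corrected statements: recurrence should hold along trajectories and in Cesàro average, and it should hold in law when $H$ is perfect. We prove both. The first turns out to require more than a first moment. We then prove the corresponding equidistribution theorem.

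Earlier results for non-semisimple $H$ concern unipotent walks [Br, BB], affine walks on tori [HLL], and walks satisfying an expansion hypothesis [EL, PSS]. Rates of convergence are known for Zariski-dense walks on simple groups [BH].

### 1.1 Main results

A real algebraic group $H$ is *generated by unipotents* if its real unipotent elements generate a Zariski-dense subgroup. We write $\bar g$ for the image of $g\in H$ in the largest unipotent quotient of $H$.

**Definition 1.1.** A probability measure $\mu$ on a real linear group is *admissible* if the Zariski closure $H$ of the group generated by its support is generated by unipotents, and one of the following holds.

- **(M1)** $H$ is perfect and $\int\log\|g\|\,d\mu(g)<\infty$.
- **(M2)** $\int\|g\|^\alpha d\mu(g)<\infty$ for some $\alpha>0$, and $\int\|\log\bar g\|^2d\mu(g)<\infty$.

Compactly supported measures satisfy (M2). No symmetry, centering or aperiodicity is assumed. Admissibility is preserved by morphisms of algebraic groups. We write $\overline{\mathrm d}$ for the upper density of a set of integers.

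**Theorem A (Non-escape at infinity).** *Let $G$ be a real Lie group, $\Lambda$ a lattice, and $\mu$ a probability measure on $G$ such that $\mathrm{Ad}_*\mu$ is admissible, with Zariski closure $H$. Given a compact set $K\subset\Omega$ and $\varepsilon>0$, there is a compact set $K'$ such that for all $x\in K$:*

1. *almost surely $\overline{\mathrm d}\{n: x_n\notin K'\}\le\varepsilon$, and hence $\liminf_n\frac1n\sum_{k<n}(\mu^{*k}*\delta_x)(K')\ge1-\varepsilon$;*
2. *if $H$ is perfect, then $(\mu^{*n}*\delta_x)(K')\ge1-\varepsilon$ for every $n\ge0$.*

The exponent $2$ in (M2) cannot be lowered (Example 3.4).

The second result says that bounded lattice vectors are rarely almost invariant, unless they are invariant.

**Theorem B (Non-accumulation).** *Let $\mu$ be admissible, $W$ an algebraic representation of $H$, and $\Delta\subset W$ a discrete subgroup. For all $M,\varepsilon>0$ there is $\eta>0$ such that almost surely*
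$$\overline{\mathrm d}\{n:\ \exists w\in g_n\cdots g_1\Delta,\ \ \|w\|\le M,\ \ 0<\operatorname{dist}(w,W^H)\le\eta\}\le\varepsilon .$$

Let $\Gamma$ be the closed group generated by the support of $\mu$. Denote by $\mathcal S(\Gamma)$ the collection of sets $Y=\Gamma Ly$, where $L$ is a closed connected subgroup normalized by $\Gamma$ and $Y$ consists of finitely many $L$-orbits of finite volume. Such a set is closed and carries a unique $\Gamma L$-invariant probability measure $\nu_Y$.

**Theorem C (Equidistribution).** *Let $\mathbf G\subset\mathrm{SL}_d$ be a $\mathbb Q$-group and $\Lambda$ a finite-index subgroup of $\mathbf G(\mathbb Z)$ which is a lattice in $G=\mathbf G(\mathbb R)$. Let $\mu$ be an admissible measure on $G$. For every $x\in\Omega$, the set $Y=\overline{\Gamma x}$ belongs to $\mathcal S(\Gamma)$, and almost surely*
$$\frac1n\sum_{k<n}\delta_{x_k}\longrightarrow\nu_Y .$$
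*In particular $\frac1n\sum_{k<n}\mu^{*k}*\delta_x\to\nu_Y$.*

### 1.2 Dynamics of the proofs

The classical proofs of recurrence do not combine. The method of Dani and Kleinbock–Margulis [KM] needs covolumes to vary like polynomials, whereas drift functions need them to grow exponentially. Here a sublattice may move polynomially for an arbitrarily long time and then grow exponentially.

We separate the two behaviors by a comparison principle. Let $h$ be the depth function (2.2) on $X_d=\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$. Fix a linear map $s$ lifting the Lie algebra of the unipotent quotient of $H$ to that of its unipotent radical. Put $\xi_i=\exp s(\log\bar g_i)$ and $u_n=\xi_n\cdots\xi_1$.

**Theorem D (Comparison with a unipotent walk).** *Let $\mu$ be an admissible measure on $\mathrm{SL}_d(\mathbb R)$ satisfying (M2). Given a compact set $K\subset X_d$ and $\varepsilon>0$, there is $A$ such that for all $x\in K$, almost surely*
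$$\overline{\mathrm d}\{n:\ h(x_n)>\max(A,\,2h(u_nx))\}\le\varepsilon .$$

The proof follows a short vector backward in time and shows that it was almost fixed by the perfect part of $H$ from the start. Unipotent walks are treated by a stopping-time argument, run at $d$ different depths. Under (M1) we use instead a modification of the drift function of [BQ1], with the recurrence criterion of [BS].

Theorem B follows from Theorem A, applied in an auxiliary space of lattices. For Theorem C we follow the scheme of [BQ3]. This requires a countable description of the stationary measures, which we prove as a tool.

**Structure of the paper.** Section 2 collects preliminaries and Section 3 treats unipotent walks. Section 4 proves Theorems D and A, and Section 5 proves Theorem B. Section 6 describes stationary measures, Section 7 proves Theorem C, and Section 8 lists some questions.

## 2. Linear random walks and lattices

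This section fixes notation and records some consequences of the theory of random matrix products. The letters $C,c$ denote positive constants which may change from line to line. We put $g_{j,i}=g_i\cdots g_{j+1}$, define $u_{j,i}$ likewise, and write $\mathsf N(g)=\max(\|g\|,\|g^{-1}\|)$.

Write $H=S\ltimes R$, with $R$ unipotent and $S$ semisimple without compact factors. Let $H_1$ be the smallest normal algebraic subgroup containing $S$, so that $H/H_1$ is the largest unipotent quotient. For a Euclidean representation $V$ of $H$, set
$$V_0=V^{H_1},\qquad |v|=\operatorname{dist}(v,V_0).$$
The group $H$ acts unipotently on $V_0$. By complete reducibility for $S$, the space $V/V_0$ has no nonzero $H_1$-fixed vector.

Let $\mathsf a\in\operatorname{Lie}S$ be the Lyapunov vector of the image of $\mu$ in $S$. It lies in the open Weyl chamber [BQ4, Theorem 10.9]. Since $R$ acts trivially on irreducible subquotients, the Lyapunov exponents on $V$ are the eigenvalues of $\mathsf a$. The largest is positive unless $S$ acts trivially.

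We use the theorem of Furstenberg and Kifer [FK] in the following form. Suppose that every nonzero subrepresentation of $V$ has top exponent at least $\lambda$, and let $\lambda'<\lambda$. Then for unit vectors $v$, the variable $\frac1n\log\|g_{0,n}v\|$ has almost sure lower limit at least $\lambda$. Uniformly in $v$, its mean exceeds $\lambda'$ for large $n$, and it exceeds $\lambda'$ with probability tending to $1$.

**Lemma 2.1.**

- (a) *Every $v\ne0$ almost surely has nonnegative exponential growth rate. The rate is positive if $v\notin V_0$.*
- (b) *Under (M2), there is $\delta>0$ such that $\mathbb E|g_{0,n}v|^{-\delta}\le Ce^{-cn}|v|^{-\delta}$.*
- (c) *Every $\mu$-stationary probability measure on $V$ is carried by $V^H$.*

*Proof.* For (a), apply [FK] to $V/V_0$ and note that all exponents on $V_0$ vanish. For (b), fix $m$ such that $\mathbb E\log(|g_{0,m}v|/|v|)\ge1$ for all $v\notin V_0$. A second-order expansion in $\delta$ gives a contraction at time $m$, which we iterate.

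By (a) and Poincaré recurrence, a stationary probability measure lives on $V_0$. By induction on the dimension, its image in $V_0/V^H$ lives on fixed vectors. On almost every coset $v+V^H$ the walk is then a translation walk, with steps $gv-v$. Such a walk has a stationary probability measure only if its steps vanish. ∎

We write $\gamma=\gamma_h\gamma_e\gamma_u$ for the decomposition into hyperbolic, elliptic and unipotent parts.

**Lemma 2.2.** *There is a finite set $F_0\subset\Gamma$ whose hyperbolic and unipotent parts generate a Zariski-dense subgroup of $H$. In particular $F_0$ generates a Zariski-dense subgroup.*

*Proof.* The hyperbolic and unipotent parts of all elements of $\Gamma$ generate a connected normal algebraic subgroup $H'$, and finitely many of them suffice. The image of $\Gamma$ in $H/H'$ consists of elliptic elements. Zariski-dense subgroups of semisimple groups contain loxodromic elements [BQ4, Chapter 6], so $H/H'$ is unipotent, and hence trivial. ∎

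For $x\in X_d$, let $\mathcal V(x)\subset\wedge^*\mathbb R^d$ be the set of Plücker vectors, up to sign, of the primitive subgroups of $x$ of rank $0<i<d$. Put $q(v)=i(d-i)$. Let $v\neq v'$ in $\mathcal V(x)$ have the same rank, and let $v^-,v^+$ correspond to the intersection and to the primitive hull of the sum. In ranks $0$ and $d$ these are invariant unit vectors, with $q=0$. We have
$$\|v^-\|\,\|v^+\|\le\|v\|\,\|v'\|,\qquad q(v^-)+q(v^+)\le2q(v)-2. \tag{2.1}$$
The *depth* of $x$ is the proper function
$$h(x)=\min\{h\ge0:\ \|v\|\ge e^{-q(v)h}\ \text{ for all }v\in\mathcal V(x)\}. \tag{2.2}$$
Counting points in the lattice $\wedge^*x$ gives, for $t\ge0$,
$$\#\{v\in\mathcal V(x):\|v\|\le e^t\}\le Ce^{C(t+h(x))}. \tag{2.3}$$
Put $b=1/(2d^2)$, and call $v\in\mathcal V(x)$ *leading* if $\|v\|<e^{-(1-2b)q(v)h(x)}$. By (2.1), there is at most one leading vector of each rank.

## 3. Unipotent random walks

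In this section $u_n=\xi_n\cdots\xi_1$ is any random walk on a unipotent group with $\mathbb E\|\log\xi_1\|^2<\infty$. We aim at the following statement.

**Proposition 3.1.** *Suppose the group lies in $\mathrm{SL}_d(\mathbb R)$. Given a compact set $K\subset X_d$ and $\varepsilon>0$, there is $A$ such that for all $x\in K$, almost surely $\overline{\mathrm d}\{n:h(u_nx)>A\}\le\varepsilon$.*

### 3.1 The size of a vector at time $t$

Write $\log\xi_j=X_0+\sum_{i=1}^ky_{j,i}X_i$, where $y_j\in\mathbb R^k$ is centered with identity covariance. Let $V$ be a unipotent representation, and choose $r\ge2$ such that any product of $r$ of the $X_i$ vanishes on $V$. For a word $w$ in $\{0,\dots,k\}$, let $X_w$ be the corresponding product and $|w|$ the length of $w$, with the letter $0$ counted twice. Put
$$o_t(v)^2=\sum_{w\ne\varnothing}t^{|w|}\|X_wv\|^2,\qquad\|v\|_t^2=\|v\|^2+o_t(v)^2 .$$
For $t\le t'$ we have
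$$\|v\|_t\le\|v\|_{t'}\le(t'/t)^r\|v\|_t,\qquad o_{4t}(v)\ge2o_t(v). \tag{3.1}$$

Let $\mathbb T$ be the algebra of noncommutative polynomials in $e_0,\dots,e_k$, modulo terms of degree at least $r$. Let $\Sigma_s^t=\sum_wc_we_w$ be the product, over $j=s,\dots,1$, of the elements $\exp(e_0/t+\sum_iy_{j,i}e_i/\sqrt t)$. Then
$$u_s=\sum_wc_wt^{|w|/2}X_w .$$
Let $Z_t$ be the largest $\ell^1$-norm of $(\Sigma^t_s)^{\pm1}$ for $s\le\lceil t\rceil$. Each $t^{|w|/2}X_w$ has operator norm at most $1$ for $\|\cdot\|_t$. So for $s\le\lceil t\rceil$,
$$\|u_s^{\pm1}v\|_t\le Z_t\|v\|_t,\qquad\|u_sv-v\|\le Z_t\,o_t(v). \tag{3.2}$$

**Lemma 3.2.**

- (a) *For every $p$ and all $t\ge1$, $z>0$, we have $\mathbb P(Z_t>z,\ \max_{j\le\lceil t\rceil}\|y_j\|\le\sqrt t)\le C_pz^{-p}$. The family $(Z_t)_{t\ge1}$ is tight.*
- (b) *For $\varepsilon>0$ there is $\delta>0$ such that $\mathbb P(\|u_sv\|<\delta\|v\|_t)\le\varepsilon$ for all $v$ and $t\ge1$. Here $s$ is uniform in $\{0,\dots,\lceil t\rceil-1\}$ and independent of the walk.*

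*Proof.* (a) Replace $y_j$ by $0$ when $\|y_j\|>\sqrt t$. Each factor $a$ of $\Sigma^t_s$ is then bounded and satisfies $\|\mathbb E(a-1)\|+\mathbb E\|a-1\|^2\le C/t$. For a Euclidean norm and even $p$, it follows that $\|\Sigma^t_s\|^p(1+C_p/t)^{-s}$ is a supermartingale. The maximal inequality gives the bound, since inversion is polynomial. Tightness follows because $t\,\mathbb P(\|y_1\|>\sqrt t)\to0$.

(b) For bounded $t$ this follows from (a) and (3.2). As $t\to\infty$, the central limit theorem on Lie groups [SV] shows that $\Sigma_s^t$ converges in law. The limit is the diffusion with generator $e_0+\frac12\sum_{i\ge1}e_i^2$, on the group generated by the $\exp\mathbb Re_i$, taken at a uniform time in $[0,1]$.

This law is carried by the open set where the coefficient of $e_0$ lies in $(0,1)$. It is annihilated there by the adjoint of the generator, so it is smooth there by Hörmander's theorem [Hö]. The group spans $\mathbb T$, so the law charges no proper linear subspace. Now $u_sv/\|v\|_t$ is the image of $\Sigma^t_s$ under a linear map of Hilbert–Schmidt norm $1$. The claim follows from the compactness of the set of such maps. ∎

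For $V=\wedge^*\mathbb R^d$, apply (2.1) to the lattice $u_sx$, for an outcome on which $Z_t\le C$ and $\|u_sv^\pm\|\ge\delta\|v^\pm\|_t$. We get a constant $C_0$ such that
$$\|v^-\|_t\|v^+\|_t\le C_0\|v\|_t\|v'\|_t\qquad(t\ge1). \tag{3.3}$$

### 3.2 Recurrence of empirical measures

**Lemma 3.3.** *For $\varepsilon>0$ there is $M>1$ with the following property. Let $\mathcal V\subset V$ be a set of vectors of norm at least $2$, whose counting function grows at most polynomially. Almost surely, all $n$ outside a set of upper density at most $\varepsilon$ satisfy one of the following:*

1. *$\|u_nv\|\ge1/M$ for all $v\in\mathcal V$;*
2. *there are $t\ge1$ and $v_*\in\mathcal V$ such that $\|u_nv\|_t\ge1/M$ for all $v\in\mathcal V$, and $1/M\le\|u_nv_*\|\le\|u_nv_*\|_t\le M$.*

*Proof.* Let $t(n)$ be the least $t\ge1$ such that $\|u_nv\|_t\ge1$ for all $v\in\mathcal V$. It is finite, because only finitely many vectors $u_nv$ have norm less than $1$ and none of them is killed by all the $X_i$. Cut time into consecutive blocks, giving the block that starts at $n$ the length $\lceil t(n)\rceil$.

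If $t(n)=1$, then (1) holds for $M$ large. Otherwise $\|u_nv_*\|_{t(n)}=1$ for some $v_*$. By (3.2) and Lemma 3.2, we can choose $M$ so that, conditionally on the past, the expected proportion of times in the block which fail (2) is at most $\varepsilon$.

To apply a law of large numbers we must show that blocks are short. For $T=2^l$, put
$$L_l=\min\Big(l,\ \inf_{v\in\mathcal V}\max\big(\|v\|_T,\,1/o_T(v)\big)\Big).$$
By (3.1), a given $v$ satisfies $1/L\le o_{2^l}(v)\le L$ for only $O(\log L)$ values of $l$. Hence $\#\{l:L_l<L\}$ is at most polynomial in $L$, and $\sum_lL_l^{-p}<\infty$ for some $p$. Also $\sum_l2^l\,\mathbb P(\|y_1\|^2>2^l)<\infty$. By Lemma 3.2(a) and Borel–Cantelli, almost surely $Z_T\le L_l^{1/2}$ for all large $l$.

Let $n<T$ with $t(n)>1$, and put $\eta=\min(1,t(n)/T)$. By (3.1) and (3.2),
$$\|v_*\|_T\le Z_T\eta^{-r},\qquad1\le\|v_*-u_nv_*\|\le Z_T\,o_T(v_*).$$
So $L_l\le Z_T\eta^{-r}$, which gives $\eta\le\eta_l:=L_l^{-1/(2r)}$. For large $l$, all blocks starting before $T$ therefore have length at most $2\eta_lT$.

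Consider the blocks starting before $T$, and stop just before the first one longer than $2\eta_lT$, if there is one. Their lengths are predictable, with sum of squares at most $6\eta_lT^2$. By Azuma's inequality, the number of failing times in them exceeds its compensator by $\varepsilon T$ with probability at most $e^{-c\varepsilon^2/\eta_l}$. This is summable in $l$. So the failing times have upper density $O(\varepsilon)$, with an absolute constant. ∎

*Proof of Proposition 3.1.* Put $m=\log M$. Apply Lemma 3.3 to the sets $\{e^{Aq(v)}v:v\in\mathcal V(x)\}$, for the $d$ levels $A=A_0+3mj$, $1\le j\le d$, where $A_0\ge1+\max_Kh$. It suffices to show that, for $A_0$ large, alternative (2) cannot hold at all these levels at the same time $n$.

If it did, two levels $A<A'$ would have witnesses $(t,v)$ and $(t',v')$, with $v,v'\in\mathcal V(u_nx)$ of the same rank. Write $q=q(v)$. Then
$$\|v'\|\le\|v'\|_{t'}\le e^{m-A'q}<e^{-m-Aq}\le\min(\|v\|,\|v'\|_t).$$
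Thus $v\ne v'$ and $t'<t$, whence $\|v\|_{t'}\le e^{m-Aq}$. Apply (3.3) at $t'$, and bound $\|v^\pm\|_{t'}$ from below using level $A'$. We obtain
$$2A'\le4m+\log C_0+(A'-A)q,$$
which is false for $A_0$ large. ∎

We end the section by showing that the second moment is needed.

**Example 3.4 (Escape of mass).** Let $u(t)$ act on $\mathbb R^2$ by $(a,b)\mapsto(a+tb,b)$. Using a Liouville number, choose a lattice $x$ with vectors $(a_k,b_k)$, where $b_k\ne0$ is as small as we wish in terms of $a_k$ and the previous vectors. Put $T_k=-a_k/b_k$ and $n_k=\lfloor|T_k|^{2-1/k}\rfloor$. Let $\mu$ give mass $1/(2n_k)$ to each of $u(\pm T_k)$, and the remaining mass to the identity. Then $\int\|g\|^pd\mu<\infty$ for all $p<2$.

With probability bounded below, the first $2n_k$ steps include exactly one of index at least $k$, it equals $u(T_k)$, and it occurs before time $n_k$. By Kolmogorov's inequality, the partial sums of the steps of smaller index stay below $k\sqrt{n_k}|T_{k-1}|=o(1/|b_k|)$ with probability tending to $1$. On these events, $x_n$ has a nonzero vector of length $o(1)$ for all $n\in[n_k,2n_k]$. Both assertions of Theorem A(1) fail.

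## 4. Non-escape at infinity

We first prove Theorem A for admissible measures on $\mathrm{SL}_d(\mathbb R)$ acting on $X_d$, and then pass to general quotients. Until §4.3, $V=\wedge^*\mathbb R^d$.

### 4.1 Comparison with the unipotent walk

*Proof of Theorem D.* Write $v_i=g_{0,i}v$. Then
$$v_i-u_{j,i}v_j=\sum_{j\le l<i}u_{l+1,i}\,(g_{l+1}-\xi_{l+1})\,v_l, \tag{4.1}$$
and $g_{l+1}-\xi_{l+1}$ vanishes on $V_0$.

**Regular windows.** By Lemma 2.1(b), there are $\lambda,c_1>0$ with $\mathbb P(|g_{0,m}v|<e^{\lambda m}|v|)\le Ce^{-c_1m}$. By (2.3), there is $\theta>0$ such that if $h(y)\le\theta m$, then $\mathcal V(y)$ has at most $Ce^{c_1m/2}$ vectors of norm at most $e^{\theta m}$. Fix a large $C_1\ge\lambda$. Then choose $\kappa>0$ small in terms of these constants, and $\beta>0$ small in terms of $\kappa$.

Call the window $[j,j+m]$ *regular* if the following hold.

- **(R1)** The product of the $\mathsf N(g_i)$ over the window is at most $e^{C_1m}$. All the $\mathsf N(g_i)$ and $\mathsf N(u_{i,i'})$ in the window are at most $e^{\beta m}$.
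- **(R2)** Each leading $v\in\mathcal V(x_j)$ satisfies $\|g_{j,i}v\|\ge e^{-5\beta m}\|v\|$ for all $i$ in the window.
- **(R3)** If $h(x_j)\le\theta m$, each $v\in\mathcal V(x_j)$ with $\|v\|\le e^{\theta m}$ satisfies $|g_{j,j+m}v|\ge e^{\lambda m}|v|$.

Inside a window satisfying (R1), the term of index $l$ in (4.1) has norm at most $2e^{2\beta m}|v_l|$.

Conditionally on $g_1,\dots,g_j$, the window is irregular with probability at most $p_m=\min(1,Ce^{-cm})$. For (R1), use the exponential moment and the fact that a product of $m$ elements of $R$ of norm at most $L$ has norm polynomial in $mL$. For (R3), use a union bound.

For (R2) there are fewer than $d$ vectors to consider. Normalize one of them so that $\|v_j\|=1$. Up to the first time at which $|v_i|\ge e^{-4\beta m}$, (R1) and (4.1) give $\|v_i\|\ge e^{-\beta m}-2me^{-2\beta m}$. After that time, Lemma 2.1(b) shows that $|v_i|$ ever drops by a factor $e^{-\beta m}$ with probability at most $Ce^{-\delta\beta m}$.

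**Regular times.** Fix $D$ large in terms of $\kappa$. Call $n$ *regular* if every window of length $m\ge m_*$ starting in $[n-Dm,n]\cap\mathbb N$ is regular.

Let $\pi_m(T)$ be the proportion of $j<T$ for which $[j,j+m]$ is irregular. Along each class modulo $m$, these events are dominated by independent Bernoulli variables of mean $p_m$. Hence $\limsup_T\pi_m(T)\le p_m$ almost surely, and the $L^2$ maximal inequality gives $\mathbb E\sup_T\pi_m(T)\le2m\sqrt{p_m}$. By dominated convergence, the irregular times almost surely have upper density at most $\sum_{m\ge m_*}(Dm+1)p_m$. Choose $m_*$ so that this is less than $\varepsilon$.

Now let $n$ be regular with $h(x_n)>A$, where $A\ge2\max_Kh$ is large. We show that $h(u_nx)\ge h(x_n)/2$.

Let $n'\in[0,n]$ maximize $h(x_{n'})-\kappa(n-n')$, and put $h=h(x_{n'})$. Then
$$h\ge h(x_n),\qquad n-n'\le h/\kappa,\qquad h(x_i)\le h+\kappa(n'-i)\quad(i\le n'). \tag{4.2}$$
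Pick $v\in\mathcal V(x)$ with $\|v_{n'}\|=e^{-qh}$, where $q=q(v)$. Put $m_0=\lfloor bh/\kappa\rfloor$ and $j_0=n'-m_0$. By the choice of $D$ and $A$, all windows used below are regular.

**The vector was already short at time $j_0$.** We claim that $j_0\ge0$ and $\|v_i\|\le e^{-(1-b)qh}$ on $[j_0,n']$. This inequality fails at $i=0$. So if the claim is false, there is a last $i\in[\max(0,j_0),n')$ at which it fails. Since $h(x_{i+1})\le(1+b)h$, the vector $v_{i+1}$ is leading. Then (R1) and (R2) give $\|v_{n'}\|\ge e^{-6\beta m_0}\|v_i\|$. Hence $6\beta m_0>bh\ge\kappa m_0$, contrary to the choice of $\beta$.

Since $h(x_{j_0})\le2h\le\theta m_0$, (R3) now gives $|v_{j_0}|\le e^{-\lambda m_0}$.

**It was close to $V_0$ at all earlier times.** Suppose that $j\le j_0$ and $\ell=n'-j$ satisfy
$$|v_j|\le e^{-\lambda\ell},\qquad\|v_j\|\le e^{2\beta\ell}. \tag{4.3}$$
This holds for $j=j_0$. Put $m=\lfloor\lambda\ell/(2C_1)\rfloor\le\ell/2$ and $j'=\max(0,j-m)$. By (R1), $|v_i|\le e^{-\lambda\ell/2}$ on $[j',j]$. By (4.1), $\|v_j-u_{j',j}v_{j'}\|\le1$, so
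$$\|v_{j'}\|\le e^{2\beta(\ell+m)}\le e^{\theta m}.$$
Also $h(x_{j'})\le\theta m$, by (4.2) and the choice of $\kappa$. If $j'>0$, (R3) shows that (4.3) holds at $j'$. Iterating, we get
$$|v_i|\le e^{-\lambda(n'-i)/3}\qquad(0\le i\le j_0).$$

**Conclusion.** Apply (4.1) between $0$ and $j_0$, using the window $[l,n']$ for the term of index $l$:
$$\|v_{j_0}-u_{j_0}v\|\le\sum_{\ell>m_0}2e^{2\beta\ell-\lambda\ell/3}\le e^{-qh}.$$
Finally $\mathsf N(u_{j_0,n})\le e^{2\beta h/\kappa}\le e^{h/4}$. Thus $\|u_nv\|\le2e^{h/4-(1-b)qh}\le e^{-qh/2}$, as required. ∎

Theorem D and Proposition 3.1 give Theorem A(1) on $X_d$ under (M2).

### 4.2 A drift function for perfect groups

Assume (M1), so that $V_0=V^H$. We may suppose $H\neq1$. We use the following criterion [BS, Theorem D]. Let $f\ge0$ be a function of a Markov chain $(X_n)$. Suppose that its increments are stochastically dominated by an integrable variable and, outside a sublevel set, by an integrable variable of negative mean. Then for $\varepsilon>0$ there is $M$ such that $\mathbb P_x(f(X_n)>M)<\varepsilon+Cf(x)/n$, and almost surely $\overline{\mathrm d}\{n:f(X_n)>M\}<\varepsilon$.

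Let $0<\lambda_1<\lambda_2<\cdots$ be the positive eigenvalues of $\mathsf a$ on $V$, and put $\lambda_0=0$. Let $V_j$ be the largest subrepresentation on which all eigenvalues are at most $\lambda_j$. For $j=0$ this is the space $V_0$ above. Put $V_{-1}=0$ and, for $t\ge0$,
$$\Psi_t(v)=\max_{j\ge0}\big(\lambda_jt+\log\operatorname{dist}(v,V_{j-1})\big).$$

**Lemma 4.1.** *With the notation of (2.1), $\Psi_t(v^-)+\Psi_t(v^+)\le\Psi_t(v)+\Psi_t(v')+C$.*

*Proof.* Let $O$ be a compact neighborhood of $1$ in $H$, and $p_j$ the projection to the eigenspaces of $\mathsf a$ with eigenvalue at least $\lambda_j$. The seminorm $\sup_{k\in O}\|p_jkv\|$ has kernel $V_{j-1}$. Hence
$$\Psi_t(v)=\log\sup_{k\in O}\|e^{t\mathsf a}kv\|+O(1).$$
As $H$ is irreducible, polynomial maps $P,Q$ of bounded degree on $H$ satisfy $\sup_O\|P\|\,\sup_O\|Q\|\le C\sup_O(\|P\|\|Q\|)$, by compactness. It remains to apply (2.1) to the lattices $e^{t\mathsf a}kx$. ∎

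This replaces the key inequality of [BQ1]. Since $V_0$ need not have an invariant complement, we also soften the threshold used there. Put
$$\tau(v)=\min_{j\ge1}\frac{-\log\operatorname{dist}(v,V_{j-1})}{\lambda_j},\qquad\varphi(v)=\max\Big(0,\ \tau(v)+\frac2{\lambda_1}\log(1-\|v\|)\Big),$$
with $\varphi(v)=0$ if $\|v\|\ge1$.

If $0<\varphi(v)<\infty$, then $|v|\le e^{-\lambda_1\varphi(v)}(1-\|v\|)$. Moreover $\|gv-v\|\le2\mathsf N(g)|v|$. So when $\lambda_1\varphi(v)\ge\log(4\mathsf N(g))$, the numbers $1-\|gv\|$ and $1-\|v\|$ agree up to a factor $2$, and
$$\varphi(gv)=\max\big(0,\ \varphi(v)+\tau(gv)-\tau(v)+O(1)\big). \tag{4.4}$$
Applying this also to $g^{-1}$, we get, whenever $\varphi(v)$ is finite,
$$|\varphi(gv)-\varphi(v)|\le C+C\log\mathsf N(g). \tag{4.5}$$

Define
$$f_A(x)=\max_{v\in\mathcal V(x)}\varphi(e^{Aq(v)}v).$$
This function is proper, it vanishes on $K$ for $A$ large, and the set where it is finite is invariant.

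Suppose that two vectors of the same rank have value at least $t>0$. Both satisfy $\Psi_t+Aq\le0$. By Lemma 4.1 and (2.1), one of $v^\pm$ satisfies $\Psi_t+Aq\le-A+C$. For $A$ large it belongs to $\mathcal V(x)$ and has value at least $t+cA$. Consequently, if $cA<f_A(x)<\infty$, fewer than $d$ vectors have value greater than $f_A(x)-cA$.

By (4.5), the increments of $f_A$ over $m$ steps are bounded by $Z=C+C\sum_{i\le m}\log\mathsf N(g_i)$. The variables $Z/m$ are uniformly integrable. Choose $\alpha<1/2$ such that, for all $m$, the integral of $Z$ over any event of probability at most $\alpha$ is at most $m/12$.

Apply [FK] to the spaces $V/V_{j-1}$. For $m$ large and every $v\notin V_0$, we have $\tau(g_{0,m}v)\le\tau(v)-m/2$ with probability at least $1-\alpha/(2d)$. Now take $A$ large in terms of $m$, and suppose $f_A(x)>2cA$. Use (4.4) for the fewer than $d$ vectors above and (4.5) for the others. We find that $f_A$ decreases by at least $m/3$ with probability at least $1-\alpha$.

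The increment is thus dominated by the variable equal to $Z$ on its top $\alpha$-quantile and to $-m/3$ elsewhere, whose mean is negative. The criterion gives both assertions of Theorem A along large multiples of $m$. The remaining times are handled by the tightness of $\mu^{*i}$ for bounded $i$, together with the law of large numbers.

### 4.3 General quotients

*Proof of Theorem A.* We use the reduction of [BQ1, §6] and [BS, §4.2]. The conclusions pass in both directions through proper surjective equivariant maps, and they pass to products.

Let $\mathfrak s$ be the quotient of $\operatorname{Lie}G$ by its amenable radical. The image of $\Lambda$ in $\operatorname{Aut}\mathfrak s$ is a lattice, and the induced map of quotients is proper. Up to finite covers, we may thus assume that $G$ is adjoint semisimple without compact factors and that $\Lambda$ is irreducible. If $\Lambda$ is arithmetic, a compact extension of $\Omega$ maps properly to some $X_d$, and we are done.

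Otherwise $G$ has real rank one, by Margulis' arithmeticity theorem. If $H$ is semisimple, the result is [BS, Theorem A]. If not, $H$ lies in a proper parabolic subgroup. It is then unipotent, being generated by unipotents.

In that case [GR] provides a representation and a $\Lambda$-invariant set $\mathcal V_0$ of vectors with two properties. First, $g\Lambda\to\infty$ exactly when $\min_{v\in\mathcal V_0}\|gv\|\to0$. Second, the sets $\{g:\|gv\|\le1\}$, for $v$ up to sign, define disjoint horoballs. By a volume comparison, $\mathcal V_0$ has polynomial growth. Apply Lemma 3.3 to $e^Ag\mathcal V_0$, where $x=g\Lambda$ and $e^A\ge M$ is large in terms of $K$. In alternative (2), $u_nv_*$ is the shortest vector. So both alternatives confine $x_n$ to a compact set. ∎

## 5. Non-accumulation on invariant vectors

The uniformity of Theorem A over compact sets is all that this section needs.

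*Proof of Theorem B.* Let $W_1$ be the span of $\Delta\cap W^H$, and put $W'=W/W_1\oplus W/W^H$. Call a subgroup of $W'$ *separated* if it has no nonzero vector of norm less than $1$.

A maximal separated subgroup is a lattice of bounded covolume. Indeed, a subgroup of smaller rank can be enlarged. A lattice of large covolume lies in a family of widely spaced parallel hyperplanes, and we may adjoin half of a vector from the first nonzero layer. So, after a bounded rescaling, the maximal separated subgroups lie in a compact set of unimodular lattices.

By Theorem A, there is therefore $\delta>0$ such that for every separated $\Delta'$, almost surely, the times at which $g_{0,n}\Delta'$ has a nonzero vector of norm at most $\delta$ have upper density at most $\varepsilon$.

The image of $\Delta$ in $W/W_1$ is discrete and meets $W^H/W_1$ trivially. Hence for $s$ large the group
$$\Delta'=\Big\{\Big(\frac{\delta}{2M}\,w,\ sw\Big):w\in\Delta\Big\}\subset W'$$
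is separated. The theorem follows with $\eta=\delta/(2s)$. ∎

## 6. Stationary measures

Theorem C requires a description of stationary measures by countably many linear conditions, given in Proposition 6.6. The model is [BQ2, BQ3]. The work [EL] goes well beyond the semisimple case, and no priority is claimed for the qualitative rigidity statements below. We give full proofs because we need this precise form.

So that we can pass to quotients, $G$ is here a Lie group with a homomorphism to some $\mathrm{GL}(E)$, whose kernel is finite and whose image is open in a real algebraic group. The subgroup $\Lambda$ preserves a lattice $E_{\mathbb Z}\subset E$, and need not have finite covolume. Zariski closures, Jordan decompositions and admissibility refer to $\mathrm{GL}(E)$.

We fix an admissible $\mu$ and an ergodic stationary probability measure $\nu$ on $\Omega=G/\Lambda$. The adjoint action on $\mathfrak g$ is written $gw$.

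Let $\tilde\nu$ be the lift of $\nu$ to $G$, and put $m_\nu(Q,g\Lambda)=\tilde\nu(Qg)$. We usually omit the subscript. Suppose that $Q=Q^{-1}$ is a union of $n$ sets $A$ with $AA^{-1}\subset Q'$. Then for all $g$ and all probability measures $\nu'$,
$$\int_{Qg}\frac{d\tilde\nu(g')}{\tilde\nu(Q'g')}\le n,\qquad\int\frac{m_{\nu'}(Q,x)}{m_\nu(Q',x)}\,d\nu(x)\le n. \tag{6.1}$$
Each set $Ag$ contributes at most $1$ to the first integral. The second bound follows by Fubini on $(G\times G)/\Lambda$.

### 6.1 Invariance

The next statement is an invariance principle in the spirit of [AV]. Its use of submodularity is akin to the subcritical estimates of [BH].

**Proposition 6.1.** *The measure $\nu$ is $\Gamma$-invariant.*

*Proof.* Let $B$ be the unit ball of $\mathfrak g$. For a symmetric convex body $B'$, put
$$D_r(B')=\int\log\frac{m(\exp rB',x)}{m(\exp rB,x)}\,d\nu(x).$$
By (6.1) this is bounded as $r\to0$, and $|D_r(g^{-1}B)|\le C+C\log\mathsf N(g)$ uniformly in small $r$. Let $\Phi(B')$ be its value under a fixed translation-invariant mean in $-\log r\to+\infty$. Then $\Phi$ is monotone, and $\Phi(tB')=\Phi(B')+\alpha\log t$ for some $\alpha\ge0$.

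**Lower bound.** For $Q=\exp rB$,
$$\log\frac{m(g^{-1}Qg,x)}{m(Q,x)}=\log\frac{m_{g\nu}(Q,gx)}{m_\nu(Q,gx)}+\log\frac{m(Q,gx)}{m(Q,x)}.$$
Integrate against $\mu^{*n}\otimes\nu$. By (6.1), the first term on the right has uniformly integrable negative part. The second term thus has integrable positive part. By stationarity it is a difference of two variables with the same law, so its integral is zero.

In the first term, (6.1) lets us replace $Q$ by a Riemannian ball at a bounded cost. Besicovitch's differentiation theorem and Fatou's lemma then give
$$I_n:=\int\mathrm{KL}(g\nu\,\|\,\nu)\,d\mu^{*n}(g)\le\mathbb E\,\Phi(g_{0,n}^{-1}B)+C, \tag{6.2}$$
where $\mathrm{KL}$ is relative entropy. To exchange the mean with the integral, partition $G$ into countably many pieces on which $g^{-1}B$ varies by a factor at most $2$, and use the uniform bound above for the tail.

In particular $g\nu\ll\nu$ for almost every $g$, and the chain rule gives $I_n=nI_1$. It remains to show that the right side of (6.2) is at most $o(n)$.

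**Supermodularity.** For symmetric neighborhoods $Q,Q'$ of $1$, we have
$$\int\frac{m(Q,x)\,m(Q',x)}{m(Q^2\cap Q'^2,x)\,m(Q'Q^2,x)}\,d\nu(x)\le1 .$$
To see this, write the left side as an integral over triples $(x,y,z)\in G^3/\Lambda$ with $y\in Qx$ and $z\in Q'x$. Bound $m(Q'Q^2,x)$ from below by $m(Q'Q,y)$. For fixed $y,z$, the integral of $1/m(Q^2\cap Q'^2,x)$ over $Qy\cap Q'z$ is at most $1$. Finally integrate over $z\in Q'Qy$.

Jensen's inequality now gives
$$\Phi(B')+\Phi(B'')\le\Phi(B'\cap B'')+\Phi(B'+B'')+C. \tag{6.3}$$

For a subspace $W$, put $B_{W,t}=B+e^t(B\cap W)$. Applying (6.3) to $B_{W,t+s}$ and $e^tB$ shows that $\Phi(B_{W,t})+C$ is subadditive in $t$. So $\phi(W)=\lim_t\Phi(B_{W,t})/t$ exists and is upper semicontinuous. It is monotone, it is supermodular by (6.3), and $\phi(\mathfrak g)=\alpha$.

Starting from $F_0=0$, choose $F_j\supsetneq F_{j-1}$ maximizing the slope $\theta_j=(\phi(F_j)-\phi(F_{j-1}))/\dim(F_j/F_{j-1})$, until $\mathfrak g$ is reached. The slopes are nonincreasing. Supermodularity gives
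$$\phi(W\cap F_j)-\phi(W\cap F_{j-1})\le\theta_j\dim\frac{W\cap F_j}{W\cap F_{j-1}}.$$
Hence there are $c_j\ge0$ such that $\phi(W)\le\sum_jc_j\dim(W\cap F_j)$, with equality for $W=\mathfrak g$.

**Upper bound.** Let $\chi_1<\dots<\chi_p$ be the Lyapunov exponents on $\mathfrak g$, and $W_1\subset\dots\subset W_p$ the random Oseledets filtration. Put
$$B^{(i)}=e^{-n\chi_i}B+\sum_{l<i}e^{-n\chi_l}(B\cap W_l).$$
Almost surely $g_{0,n}^{-1}B\subset e^{o(n)}B^{(p)}$. Up to bounded dilations, the sum of $B^{(i+1)}$ and $e^{-n\chi_i}B$ is $B^{(i)}$, and their intersection is $e^{-n\chi_{i+1}}B_{W_i,\,n(\chi_{i+1}-\chi_i)}$. So (6.3) gives
$$\limsup_n\frac{\Phi(g_{0,n}^{-1}B)}n\le-\alpha\chi_p+\sum_{i<p}(\chi_{i+1}-\chi_i)\phi(W_i)\le-\sum_jc_j\sum_i\chi_i\dim\frac{F_j\cap W_i}{F_j\cap W_{i-1}}.$$
The inner sum is the growth rate of the Plücker vector of the deterministic space $F_j$. It is nonnegative by Lemma 2.1(a). Uniform integrability and (6.2) give $I_1=0$. ∎

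### 6.2 Additional invariance

We call a measure *unipotently invariant* if it is preserved by a nontrivial one-parameter unipotent subgroup. The following argument is adapted from [BQ2].

**Lemma 6.2.** *If some nonzero $\nu'\le C\nu$ is an average of unipotently invariant probability measures, then $\nu$ is unipotently invariant.*

*Proof.* Consider the space of pairs $(w,x)$, with $w\in\mathfrak g$ a nilpotent unit vector, and the flow $(w,x)\mapsto(w,e^{sw}x)$. The natural action of $\Gamma$ preserves the set of flow-invariant measures. Normalize $\nu'$, lift it to such a measure, and take a Cesàro limit under $\mu$. The limit is stationary and flow-invariant, and by ergodicity it projects to $\nu$.

By Ratner's theorem [R1], its ergodic components for the flow are homogeneous measures, whose connected stabilizers $L$ contain $e^{\mathbb Rw}$. Such a measure normalizes the Haar measure of $L$, and so determines equivariantly a vector $\pm p\in\wedge^{\dim L}\mathfrak g$. By Lemma 2.1(c), $p\otimes p$ is almost surely $H$-fixed.

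Conditioning on $p\otimes p$ therefore decomposes $\nu$ into stationary measures, each invariant under one such group $L$. By ergodicity they equal $\nu$. ∎

Let $Z_1$ be the connected subgroup with Lie algebra $\mathfrak g_0=\mathfrak g^{H_1}$.

**Proposition 6.3.** *If $\nu$ charges no $Z_1$-orbit, then it is unipotently invariant.*

*Proof.* Choose $\gamma\in\Gamma$ with loxodromic image in $H/R$, and a Levi factor $S$ containing $\gamma_h$. Let $H^+,H^0,H^-$ be the subgroups of $H$ expanded, centralized and contracted by $\gamma_h$. An element of the Zariski-open set $H^-H^0H^+$ is written $k=k^-k^0k^+$. Let $\mathfrak g^+$ be the subalgebra expanded by $\gamma$, and put
$$\mathfrak v=(\mathfrak g^+)^{H^+},\qquad\mathfrak u=\{v\in\mathfrak v:\ (\gamma^nk\gamma^{-n}v)_{n\ge0}\text{ is bounded for all }k\in H^0\}.$$
These are subalgebras consisting of nilpotent elements.

Let $X=\operatorname{ad}\log\gamma_u$. Expanding $\gamma^na\gamma^{-n}v$ as an exponential polynomial in $n$ shows that $v\in\mathfrak v$ lies in $\mathfrak u$ exactly when $[X,a]v=0$ for all $a$ in the span of $\operatorname{Ad}H^0$. By the Leibniz rule, $\mathfrak u$ is $H^0$-invariant. On $\mathfrak u$, both $\gamma_h$ and $\gamma_u$ commute with $H^0$.

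A *coupling* will mean a nonzero finite measure on pairs $(x,v)\in\Omega\times(\mathfrak g\smallsetminus0)$ under which the laws of $x$ and $e^vx$ are bounded by multiples of $\nu$.

**Step 1: there is a coupling carried by $\mathfrak v$.** Let $F\subset\Gamma$ be a finite set spanning the algebra $\mathcal A=\operatorname{span}\operatorname{Ad}H$. Fix small $\delta,\epsilon>0$. For $T$ large and $n\le T$, put
$$Q_n=\{e^w:\ \|w\|\le e^{-\epsilon T},\ \|\gamma^nkw\|\le\delta\ \text{ for all }k\in F\},\qquad m_n(x)=m(Q_n,x).$$

We first show that $m_T$ is exponentially small. The largest subrepresentation on which $\gamma$ has no expansion is $\mathfrak g_0$, so $e^w\in Q_T$ implies $|w|\le Ce^{-cT}$. Let $g$ be a random word of length $\lfloor c'T\rfloor$ in the generators of Lemma 2.2 and their inverses. If $c'$ is small, independently of $\epsilon$, then $\|gw\|\le\delta$ for all these $w$ and $T$ large.

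Take a compact set $K$ with $\nu(K)\ge0.9$. The set $\Omega'$ of points $x$ with $\mathbb P(gx\in K)\ge1/2$ has measure at least $0.8$. For $x\in\Omega'$ and $w\notin\mathfrak g_0$, Lemma 2.1(b) shows that $gx\in K$ and $|gw|>|w|$ with probability at least $1/4$.

The measure $\tilde\nu\otimes\tilde\nu$ on pairs $(x,e^wx)$ is $\Gamma$-invariant, and by hypothesis it does not charge $\{w\in\mathfrak g_0\}$. Changing variables to $(gx,gw)$, we get
$$\frac14\int_{\Omega'}m_T\,d\nu\le C_K\sup_v\mathbb P(|g^{-1}v|<|v|)\le Ce^{-cT},$$
with $c$ independent of $\epsilon$.

On the other hand, for $n_0$ a small multiple of $\epsilon T$, the set $Q_{n_0}$ is the whole ball of radius $e^{-\epsilon T}$. So $m_{n_0}\ge m_T$ everywhere, and $m_{n_0}\ge e^{-\epsilon T(1+\dim G)}$ on most of $\Omega$. For $\epsilon$ small we obtain $\int\log(m_{n_0}/m_T)\,d\nu\ge cT$. Hence for some $n\in[n_0,T)$, the function $s=m(Q_n\smallsetminus Q_{n+1},\cdot)/m_{n+1}$ satisfies $\int\log(1+s)\,d\nu\ge c$.

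Each $Q_n$ is an intersection of boundedly many conjugates of small balls. So (6.1) applies to $Q_n$ and $Q_{n+1}$ with a uniform constant, and $\int s\,d\nu\le C$. Since $\log(1+s)\le s/\sqrt{1+s}$, Cauchy–Schwarz gives $\int\frac s{1+s}\,d\nu\ge c$.

Restrict the measure on pairs to $e^w\in Q_n\smallsetminus Q_{n+1}$, and divide it by $m(Q_n\cup Q_{n+1},x)$. The result has mass at least $c$, and by (6.1) both marginals are at most $C\nu$. For some $k\in F$, a definite part of it satisfies $\|\gamma^{n+1}kw\|>\delta$. Push this part by $\gamma^nk$ and take a limit as $T\to\infty$. We get a coupling, whose displacements $v$ are limits of vectors $\gamma^nkw$.

These limits lie in $\mathfrak g^+$ because $\|w\|\le e^{-\epsilon T}$. For $Y\in\operatorname{ad}\operatorname{Lie}H^+$ we have $Y\gamma^nkw=\gamma^na_nw$, where $a_n=\gamma^{-n}Y\gamma^nk$ tends to $0$ in $\mathcal A$. So $Yv=0$, and $v\in\mathfrak v$.

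**Step 2: there is a coupling carried by $\mathfrak u$.** Let $J$ be the radical of $\mathcal A$. It contains $X$, because $\gamma_u\in R$. Choose a coupling carried by $\mathfrak v\cap J^i\mathfrak g$ with $i$ maximal. Restrict it to a subspace $W$ of minimal dimension among those of positive mass.

Suppose $W\not\subset\mathfrak u$. By Zariski density there is $k\in\Gamma\cap H^-H^0H^+$ such that $\gamma^nk^0\gamma^{-n}|_W$ is unbounded. Its growth is at most polynomial. Along a subsequence, we can thus choose $j\to\infty$, with $j=O(\log n)$, such that $\gamma^{n-j}k^0\gamma^{-n}|_W$ has a nonzero limit $P:W\to\mathfrak v$.

Since $X\in J$, the maps $\gamma^nk^0\gamma^{-n}|_W$ are bounded modulo $J^{i+1}\mathfrak g$. So $P(W)\subset J^{i+1}\mathfrak g$. Since $k^+$ acts trivially on $\mathfrak v$ and $\gamma^{n-j}k^-\gamma^{j-n}\to1$, the elements $\gamma^{n-j}k\gamma^{-n}$ of $\Gamma$ also converge to $P$ on $W$. Push the coupling by these elements and take a limit. As $\ker P$ has no mass, we get a coupling which contradicts the maximality of $i$.

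**Step 3: the leafwise measures have a linear symmetry.** Put $U=\exp\mathfrak u$. We use the standard theory of leafwise measures along a group contracted by $\gamma^{-1}$; see [LS], [MT, §9] and [EiL, §§6–7].

The leafwise measures $\sigma_x$ of $\nu$ are Radon measures on $U$, defined up to a scalar, with $\sigma_{ux}u\propto\sigma_x$ and $\sigma_{\gamma x}\propto\gamma\sigma_x\gamma^{-1}$. There is a measurable partition $\zeta$, refined by $\gamma^{-1}\zeta$ with finite conditional entropy, whose atoms are $B_xx$ with $B_x$ a bounded neighborhood of $1$ in $U$. Its conditional measures are given by $\sigma_x|_{B_x}$. By Step 2, no set of full measure meets each $U$-orbit at most once. So $\Omega_1=\{x:\sigma_x\not\propto\delta_1\}$ has positive measure.

For $k^{\pm1}\in H^-H^0H^+$, put $q_k=(k^{-1})^0k^0|_{\mathfrak u}$. If $v\in\mathfrak u$ is an eigenvector of $\gamma_h$, then $k^0v$ is the component of $kv$ with the same eigenvalue. Let $w_0\in S$ represent the longest element of the Weyl group. The vectors $w_0^{\pm1}v$ are fixed by $S\cap H^-$, so they have no expanded component. Hence $q_k\to0$ as $k\to w_0$. By Zariski density we can fix $k\in\Gamma$ such that $1-q_k$ is invertible.

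Let $\mathbb K$ be the compact group generated by $\operatorname{Ad}\gamma_e$. Let $\lambda$ be a Cesàro limit of the laws of
$$(x,\ \gamma^nk\gamma^{-n}x,\ \gamma_e^n)\in\Omega\times\Omega\times\mathbb K,\qquad x\sim\nu .$$
It is invariant under $(\gamma,\gamma,\gamma_e)$, and its first two marginals are $\nu$. Put $p_t=tk^0t^{-1}\in\operatorname{Aut}U$, and let $U$ act on $z=(x,y,t)$ by $u\cdot z=(ux,p_t(u)y,t)$. This action is normalized by $(\gamma,\gamma,\gamma_e)$, because $\gamma p_t\gamma^{-1}=p_{\gamma_et}$.

The leafwise measure of $\lambda$ for this action is $\sigma_x$. Indeed, given $x$, draw $u\in B_x$ according to $\sigma_x$. Then $(x,u)$ and $(ux,u^{-1})$ have the same law. At stage $n$, replacing $x$ by $ux$ multiplies the second coordinate by an element asymptotic to $p_t(u)$. The law of $x$ is fixed, so Lusin's theorem lets us pass to the limit. Thus $(z,u)$ and $(u\cdot z,u^{-1})$ have the same law. This proves the claim on $B_x$, and equivariance extends it to $U$.

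We now show that $\sigma_y\propto p_t\sigma_x$ almost surely. Consider the two nonnegative functions of $z$ given by
$$\log\frac{\sigma(B_y)}{\sigma(\gamma^{-1}B_{\gamma y}\gamma)},\qquad\sigma=\sigma_y\quad\text{or}\quad\sigma=p_t\sigma_x .$$
Their Birkhoff sums telescope. Fix a ball $B\subset U$. Using the times at which $B_{\gamma^ny}$ lies between two fixed balls, we see that the Birkhoff averages converge to
$$\chi(\sigma)=\lim_n-\tfrac1n\log\sigma(\gamma^{-n}B\gamma^n).$$
The maps $\gamma^np_t^{\pm1}\gamma^{-n}$ are bounded, so $\chi(p_t\sigma_x)=\chi(\sigma_x)$. As $x$ and $y$ both have law $\nu$, the two functions have the same finite integral.

The integral of their difference is the mean relative entropy of $p_t\sigma_x$ with respect to $\sigma_y$, both normalized on $B_y$, for the partition $\gamma^{-1}\zeta$. So these measures agree on that partition. By equivariance they are proportional on $U$.

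The same argument applies to the same measure $\lambda$, with $x,y$ exchanged and $k$ replaced by $k^{-1}$. Combining the two results, we get almost surely
$$q\sigma_x\propto\sigma_x,\qquad\text{where } q=tq_kt^{-1}.$$

**Step 4: from a symmetry to a translation.** We argue as Katok and Spatzier do [KS]. For typical $z$ with $x\in\Omega_1$, the last relation also holds at $u\cdot z$ for some $u\ne1$. Hence $\sigma_xu^{-1}q(u)\propto\sigma_x$, and $q(u)\ne u$. So the closed group $U_x=\{u:\sigma_xu\propto\sigma_x\}$ is nontrivial.

The distance from $1$ to $U_x\smallsetminus\{1\}$ tends to $0$ along backward $\gamma$-orbits. By Poincaré recurrence it is zero, so $\dim U_x>0$. Similarly, the derivative of the proportionality character on $\operatorname{Lie}U_x$ tends to $0$ along forward orbits, so it vanishes.

Thus $\sigma_x$ is right-invariant under some $e^{\mathbb Rw}$. It follows that $\nu|_{\Omega_1}$ is an average of uniform measures on unipotent arcs $s\mapsto ue^{sw}x$. Applying $\gamma^n$ preserves $\nu|_{\Omega_1}$ and makes these arcs arbitrarily long. A limit in the space of pairs (direction, point) writes $\nu|_{\Omega_1}$ as an average of unipotently invariant measures. Lemma 6.2 concludes. ∎

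### 6.3 Orbits of centralizers

**Lemma 6.4.** *Let $\Gamma_0\subset G$ be a subgroup with connected centralizer $Z$. Let $\nu'$ be an ergodic $\Gamma_0$-invariant probability measure which charges a $Z$-orbit. Then $\nu'$ is the uniform measure on a finite union $\Gamma_0Ky$ of compact orbits of a closed connected subgroup $K\subset Z$. If $\Gamma_0$ is cyclic, then $K$ is abelian.*

*Proof.* The stabilizer $\Gamma'$ of the charged orbit $Zy\simeq Z/D$ has finite index in $\Gamma_0$ and acts ergodically on that orbit. It commutes with $Z$, so it acts by right translations by elements of $N_Z(D)/D$. This group acts freely and properly. So the measure on $Zy$ is the Haar measure on a single orbit of the closure of the image of $\Gamma'$, and that closure is compact. Take $y$ in this orbit, and let $K$ be the identity component of the preimage of the closure in $Z$. ∎

**Proposition 6.5.** *Suppose that $\nu$ is not unipotently invariant.*

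1. *For $\gamma\in\Gamma$ and almost every $g\Lambda$, the hyperbolic and unipotent parts of $g^{-1}\gamma g$ lie in a countable subset of $\mathrm{GL}(E)$ which depends only on $E_{\mathbb Z}$ and the spectrum of $\gamma$.*
2. *The measure $\nu$ is as in Lemma 6.4, with $\Gamma_0=\Gamma$.*

*Proof.* By Proposition 6.3 and ergodicity, $\nu$ lives on finitely many $Z_1$-orbits. Replace $\gamma$ by a power preserving each of them. This is harmless, since hyperbolic and unipotent elements have unique roots of the same kind. Let $\nu'$ be an ergodic component for $\gamma$. By Lemma 6.2, almost no $\nu'$ is unipotently invariant.

On $\mathfrak g_0$, the element $\gamma$ acts as $e^X$, with $X=\operatorname{ad}\log\gamma_u$. Suppose that $\nu'$ charges no orbit of the connected centralizer of $\gamma$. Then a compact set of uniformly generic points contains pairs $x,e^wx$, with $w\in\mathfrak g_0$ arbitrarily small and $Xw\ne0$.

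We apply Ratner's shearing argument. Rescale time so that the polynomials $n\mapsto e^{nX}w$ converge to a nonconstant polynomial $P$, with $P(0)=0$. Its values lie in $\ker X\cap\operatorname{im}X$, which by Jacobson–Morozov is a subalgebra of nilpotent elements. Comparing the Birkhoff averages of the two points over short intervals of rescaled time shows that every $e^{P(s)}$ preserves $\nu'$. So $\nu'$ is unipotently invariant, a contradiction.

Lemma 6.4 therefore applies to $\nu'$. For almost every $g\Lambda$, some power $\gamma'$ of $g^{-1}\gamma g$ can be written $a\lambda$, with $\lambda\in\Lambda$ and $a\in A$. Here $A$ is a connected abelian group commuting with $\gamma'$, the quotient $A/(A\cap\Lambda)$ is compact, and $\operatorname{Lie}A$ has no nonzero nilpotent element.

Let $(w_i)$ be a basis of $\operatorname{Lie}A$ with $\lambda_i=e^{w_i}\in\Lambda$, and write $a=\exp\sum t_iw_i$. Triangularize $\lambda$ and the $w_i$ simultaneously. The diagonals of the $w_i$ are linearly independent over $\mathbb R$, and consist of logarithms of algebraic numbers. The diagonal of $\sum t_iw_i$ lies in a countable set determined by the spectrum of $\gamma$. So there are countably many possibilities for $(t_i)$. Since
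$$\gamma'_h=\lambda_h\prod_i\lambda_{i,h}^{t_i},\qquad\gamma'_u=\lambda_u\prod_i\lambda_{i,u}^{t_i},$$
assertion (1) follows.

By (1) and Lemma 2.2, the homomorphism $h\mapsto g^{-1}hg$ of $H$ almost surely lies in a countable set. So $\nu$ charges an orbit of the connected centralizer of $\Gamma$, which gives (2). ∎

### 6.4 A countable description

Now let $G=\mathrm{SL}_d(\mathbb R)$ and $\Lambda\subset\mathrm{SL}_d(\mathbb Z)$. A *datum* $\mathcal D$ consists of:

- a $\mathbb Q$-representation $V$ of $\mathrm{SL}_d$, with an $\mathrm{SL}_d(\mathbb Z)$-invariant lattice $V_{\mathbb Z}$;
- a rational subspace $E$, with $E_{\mathbb Z}=E\cap V_{\mathbb Z}$;
- a representation $\rho$ of $H$ on $E$.

We require that each lattice $\rho(\gamma)E_{\mathbb Z}$, $\gamma\in\Gamma$, has the form $zE_i$, where $E_i$ belongs to a finite set of lattices and $z$ to a compact subset of the centralizer of $\rho(H)$ in $\mathrm{GL}(E)$. Put
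$$\mathcal N(\mathcal D)=\{g\Lambda:\ hg|_E=g\rho(h)\ \text{ for all }h\in H\}.$$

**Proposition 6.6.** *There is a countable set of data with the following property. Every ergodic stationary probability measure is $\nu_Y$ for some $Y\in\mathcal S(\Gamma)$. Almost every point of $Y$ lies in some $\mathcal N(\mathcal D)$, where $\mathcal D$ is in this set and $\mathcal N(\mathcal D)$ is covered by members of $\mathcal S(\Gamma)$ of dimension $\dim Y$.*

*Proof.* The one-parameter unipotent subgroups preserving $\nu$ generate a group normalized by $\Gamma$. By [R1], the ergodic components of $\nu$ for this group are homogeneous. As in Lemma 6.2, their connected stabilizer $L$ is almost surely constant and normalized by $H$. By [Sh, §3], for almost every $g\Lambda$ we have $g^{-1}Lg=M^\circ$, where $M$ is the group of real points of a connected $\mathbb Q$-group without nontrivial $\mathbb Q$-characters.

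There are countably many such $M$. For each, fix by Chevalley's theorem a representation $V$ in which $M$ is the pointwise stabilizer of $E=V^M$. Let $N$ be the normalizer of $M$. By countability and ergodicity, $\nu$ lives on a single set $gN\Lambda/\Lambda$. We may take for $g\Lambda$ any typical point.

The group $\bar G=N/M^\circ$ acts on $E$ with finite kernel. With the image $\bar\Lambda$ of $N\cap\Lambda$, it fits the setting of this section. The $M^\circ$-invariant probability measures on $N/(N\cap\Lambda)$ correspond bijectively and equivariantly to the probability measures on $\bar G/\bar\Lambda$. One-parameter unipotent subgroups of $\bar G$ lift to $N$. By the definition of $L$, the image of $g^{-1}\nu$ is therefore not unipotently invariant, and Proposition 6.5 applies to it.

Let $P\subset N$ be the preimage of the group $K$ given by Proposition 6.5(2). Then $\nu=\nu_Y$, where $Y=\Gamma gP\Lambda/\Lambda\in\mathcal S(\Gamma)$. Moreover $\rho(h)=g^{-1}hg|_E$ defines a datum $\mathcal D$ with $g\Lambda\in\mathcal N(\mathcal D)$. The spectrum of $\rho(\gamma)$ is contained in that of $\gamma$ on $V$. By Proposition 6.5(1) and Lemma 2.2, $\rho$ lies in a countable set independent of $\nu$.

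Finally, suppose that $hg'|_E=g'\rho(h)$ for all $h\in H$. Then $g'^{-1}hg'\in g^{-1}hg\,M$. By continuity, $M$ may be replaced by $M^\circ$ when $h$ lies in the identity component of $H$. So a finite-index subgroup of $\Gamma$ preserves $g'P\Lambda/\Lambda$ and normalizes $g'Pg'^{-1}$. This subgroup is Zariski dense, so $H$ normalizes $g'Pg'^{-1}$ as well. Hence $\Gamma g'P\Lambda/\Lambda$ belongs to $\mathcal S(\Gamma)$, contains $g'\Lambda$, and has dimension $\dim Y$. ∎

## 7. Equidistribution

It remains to combine Theorems A and B with Proposition 6.6.

*Proof of Theorem C.* View $\Omega$ as a closed subset of $\mathrm{SL}_d(\mathbb R)/\Lambda$, and write $x=g_x\Lambda$. In this larger space, choose $Y\in\mathcal S(\Gamma)$ containing $x$, of minimal dimension. Such sets exist because $\Gamma G^\circ x$ is one.

Almost surely, every limit $\nu$ of the empirical measures is a probability measure, by Theorem A. It is stationary by Breiman's law of large numbers [BQ3, §3], and it lives on $Y$.

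An ergodic component of $\nu$ of dimension $\dim Y$ equals $\nu_Y$, since $\Gamma$ permutes the connected components of $Y$ transitively. By Proposition 6.6 and the minimality of $Y$, the other components live on countably many fixed sets $\mathcal N(\mathcal D)$ which do not meet $\Gamma x$. It suffices to show, for one such $\mathcal D$, that almost surely no limit $\nu$ charges $\mathcal N(\mathcal D)$.

Let $H$ act on $W=\operatorname{Hom}(E,V)$ by $h\cdot\psi=h\psi\rho(h)^{-1}$. Let $K$ be a compact set of elements $g$ with $g|_E\in W^H$. Suppose that $x_n=g\Lambda$, with $g$ in the $\eta$-neighborhood of $K$. Then $\psi=g|_E$ is bounded and lies within $O(\eta)$ of $W^H$. It is not in $W^H$, because $x_n\notin\mathcal N(\mathcal D)$.

Write $\rho(g_{0,n})^{-1}E_{\mathbb Z}=zE_i$, as in the definition of a datum. Since $\psi(E_{\mathbb Z})\subset g_{0,n}g_xV_{\mathbb Z}$, we have
$$\psi z\in g_{0,n}\cdot\operatorname{Hom}(E_i,\,g_xV_{\mathbb Z}).$$
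Composition with $z$ is a bounded automorphism of the representation $W$. So $\psi z$ is also bounded, within $O(\eta)$ of $W^H$, and not in $W^H$.

Apply Theorem B to the finitely many lattices $\operatorname{Hom}(E_i,g_xV_{\mathbb Z})$. Almost surely, the upper density of these times $n$ tends to $0$ with $\eta$. Thus $\nu(K\Lambda/\Lambda)=0$ for every limit $\nu$. Countably many such sets cover $\mathcal N(\mathcal D)$.

The empirical measures therefore converge almost surely to $\nu_Y$. This measure has full support in $Y$, so $Y=\overline{\Gamma x}$. Taking expectations gives the convergence of the Cesàro averages. ∎

## 8. Conclusion

Three questions are left open by these arguments.

**Non-arithmetic lattices.** Theorem A holds for every lattice, but Theorem C uses the integral structure in Sections 6.3, 6.4 and 7. One expects it to hold for all lattices.

**Moments.** The second moment in (M2) is optimal. The exponential moment is used only in Theorem D, and it may be possible to replace it by a first moment.

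**Compact factors.** If $H$ has a compact quotient, the comparison walk should live on a compact extension of a unipotent group. Section 3 would have to be extended to such walks.
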